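\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Hyperbolic curves and matrix realization of Jack functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize Jack functions of all shapes as matrix averages on an arbitrary
pencil of Hermitian matrices, for every real Jack parameter $0<\al\le2$. The
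bound is sharp. We first show that every hyperbolic plane curve has a random
interlacing curve whose Lagrange weights are Dirichlet distributed on each line
through the base point. This lifts the $\beta$-corners process from one matrix
to a pencil for all $\beta=2/\al\ge1$. We then realize sums of $\beta$-Wishart
and $\beta$-Hermite ensembles as sums of actual matrices. In particular, for
every real $\beta\ge1$ there are two random real symmetric matrices with
independent spectra, all of whose normalized linear combinations have the
$\beta$-Hermite spectrum.
\end{abstract}
\maketitle

\section{Introduction}

At $\al=2,1,\frac12$ the Jack functions are spherical functions of real,
complex and quaternionic Hermitian matrices \cite{M}. They are then averages
over a compact group, and their Littlewood--Richardson coefficients describe
the addition of random matrices. Much of the theory looks for a substitute at
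other values of $\al$. On the algebraic side there are the vertex operator
realization of Cai and Jing \cite{CJ} and Stanley's conjecture \cite{S} that
$\langle J_\mu J_\nu,J_\la\rangle\in\mathbb Z_{\ge0}[\al]$. On the analytic
side, with $\beta=2/\al$, there are the $\beta$-corners process and the
associated integral formula \cite{Ne,OO}, the tridiagonal models \cite{DE},
and an addition of spectra defined through Bessel functions \cite{GM,KX}.
These analytic models treat one spectrum at a time and have no linear
structure. Edelman \cite{E} proposed a calculus of ``ghost'' matrices to supply
one.

In this paper we show that the linear structure exists on every
two-dimensional space of matrices, for the whole interval $0<\al\le2$. Our
first result is the following realization. Given $n\times n$ Hermitian matrices
$A,B$, there are random real symmetric matrices $A_k,B_k$ of size
$k=1,\dots,n$ such that
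\[
\frac{J_\la(uA+vB)}{J_\la(1^n)}
=\E\prod_{k=1}^n\det(uA_k+vB_k)^{\la_k-\la_{k+1}}
\]
for all partitions $\la$ of length at most $n$ and all real $u,v$
(Theorem \ref{T:pencil}). For a fixed $(u,v)$ this is the formula of Okounkov
and Olshanski \cite{OO}. What is new is that one probability measure serves for
the whole pencil. The result fails for $\al>2$, and for $1<\al\le 2$ it fails
for three Hermitian matrices.

As a consequence, the multivariate Bessel function of $uA+vB$ is the Laplace
transform of a probability measure on the plane. One may compare this with
Stahl's theorem \cite{St} on $\tr e^{A+vB}$, which belongs to the limit
$\al=\infty$ and concerns one variable. Hein\"avaara's planar measure \cite{He}
represents such traces after an additional averaging.

Our second result concerns addition. For all $\beta\ge1$ we add $\beta$-Wishart
and $\beta$-Hermite terms to a given pencil of matrices. In every direction,
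the Jack moments of the sum are those prescribed by the Littlewood--Richardson
coefficients (Theorem \ref{T:addition}). A special case is a two-matrix
$\beta$-Hermite ensemble: random real symmetric $A,B$ with independent spectra,
such that $A\cos\phi+B\sin\phi$ has the $\beta$-Hermite spectrum for every
$\phi$ (Corollary \ref{C:hermite}). To our knowledge, both results were known
only at the three classical values of $\al$.

The source of both is a theorem on real plane curves (Theorem \ref{T:main}).
The characteristic polynomial of a pencil defines a hyperbolic curve, and we
construct a random curve which interlaces it and has the Dixon--Anderson
distribution on every line through the base point. No group is available to
produce this measure. We obtain it by duality from a maximum principle on the
convex set of interlacers.

Several ingredients come from earlier work. The cone of interlacers was studied
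in \cite{KPV}. The Hermitian square root of an interlacer in
Lemma \ref{L:root} is Dixon's construction in the form given by Plaumann and
Vinzant \cite{PV}. Passing from a maximum principle to a stationary measure is
the idea of Echeverr\'ia's criterion \cite{Ec}. The passage from curves back to
matrices is the Helton--Vinnikov theorem \cite{HV,LPR}. Positivity of negative
powers of hyperbolic polynomials \cite{SS,W} is a related question; it involves
one coefficient of our random curve (Remark \ref{R:sharp}).

We do not prove Stanley's positivity conjecture. For recent work on his
conjectures see \cite{Sa}, which announces a product formula when the classical
coefficient is one and refers to a formalization by Mickler. Remark
\ref{R:stanley} says what our construction gives in this direction and what it
leaves out.

In section 2 we collect the facts needed about Jack functions and hyperbolic
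forms. In section 3 we prove the maximum principle and construct the random
interlacer. Section 4 gives the realization of Jack functions on pencils, and
then treats addition.

\section{Jack functions and interlacing sequences}

We write $\theta=1/\al=\beta/2>0$. Let $P_\la$ be the monic Jack functions and
$Q_\la$ their dual basis, and put
$(t)_\la=\prod_{(i,j)\in\la}\bigl(t+j-1-\theta(i-1)\bigr)$. A symmetric function
of a Hermitian matrix means that function of its eigenvalues. For $a\in\R^n$
and $l(\la)\le n$ set
\[
\Omega_\la(a)=\frac{P_\la(a)}{P_\la(1^n)}=\frac{J_\la(a)}{J_\la(1^n)}.
\]
We use the following standard facts \cite[VI.10]{M}. The number $P_\la(1^n)$ is
$(n\theta)_\la$ times a positive constant independent of $n$. In $n$ variables,
$P_{\la+(1^n)}(a)=a_1\cdots a_nP_\la(a)$. The Cauchy identity reads
\begin{equation}\label{E:cauchy}
\sum_\nu P_\nu(y)Q_\nu(z)=\exp\Bigl(\theta\sum_{k\ge1}\frac{p_k(y)p_k(z)}k\Bigr)
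=\prod_{i,j}(1-y_jz_i)^{-\theta}.
\end{equation}
The Littlewood--Richardson coefficients are defined by
$Q_\mu Q_\nu=\sum_\la C^\la_{\mu\nu}Q_\la$. They are positive multiples of
$\langle J_\mu J_\nu,J_\la\rangle$. The Bessel function is the entire function
\begin{equation}\label{E:bessel}
F(a;z)=\sum_{l(\la)\le n}\frac{P_\la(a)Q_\la(z)}{(n\theta)_\la},
\qquad a,z\in\mathbb C^n .
\end{equation}

A $\mathrm{Gamma}(s)$ variable has density $t^{s-1}e^{-t}/\Gamma(s)$. The
Dirichlet law $\mathrm{Dir}_n(\theta)$ is the law of $n$ independent
$\mathrm{Gamma}(\theta)$ variables divided by their sum. That sum is
$\mathrm{Gamma}(n\theta)$ and is independent of the ratios.

\begin{definition}
For $a\in\R^n$, let $\Lambda(a,\cdot)$ be the law of the $n-1$ roots of
\begin{equation}\label{E:lagrange}
\sum_{i=1}^nw_i\prod_{j\ne i}(x-a_j),\qquad w\sim\mathrm{Dir}_n(\theta).
\end{equation}
These roots are real and interlace $a$. The \emph{$\beta$-corners process} with
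top row $a$ is the Markov chain $a^{(n)}=a,a^{(n-1)},\dots,a^{(1)}$ with
transition kernel $\Lambda$.
\end{definition}

For distinct $a_i$, the density of $\Lambda(a,db)$ on the interlacing region is
proportional to $\prod_{i<j}|b_i-b_j|\prod_{i,j}|a_i-b_j|^{\theta-1}$
\cite{An}. The integral formula of Okounkov and Olshanski can therefore be
stated as follows; repeated $a_i$ are covered by continuity.

\begin{theorem}\cite[\S6]{OO}\label{T:OO}
For $a\in\R^n$ and $l(\la)<n$,
\[
\int P_\la(b)\,\Lambda(a,db)=\frac{((n-1)\theta)_\la}{(n\theta)_\la}P_\la(a).
\]
Equivalently, $\int\Omega_\la(b)\,\Lambda(a,db)=\Omega_\la(a)$.
\end{theorem}

Removing the columns of full height from $\la$ and iterating gives
\begin{equation}\label{E:corners}
\Omega_\la(a)=\E\prod_{k=1}^n\bigl(a^{(k)}_1\cdots a^{(k)}_k\bigr)^{\la_k-\la_{k+1}}.
\end{equation}
For $z_1\ge\dots\ge z_n\ge0$ it is shown in \cite[\S4]{OO} that
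\begin{equation}\label{E:limit}
\lim_{\kappa\to\infty}\Omega_{[\kappa z]}(1+a/\kappa)=F(a;z),
\end{equation}
where brackets denote integer parts. The corners process commutes with affine
changes of variable. So \eqref{E:corners} shows that the convergence is locally
uniform in $a$, and that
\begin{equation}\label{E:laplace}
F(a;z)=\E\exp\sum_{k=1}^nz_k\bigl(|a^{(k)}|-|a^{(k-1)}|\bigr).
\end{equation}
Here $|a^{(k)}|$ is the sum of the entries and $|a^{(0)}|=0$. By analyticity,
\eqref{E:laplace} holds for all $z$.

\subsection{Hyperbolic forms}
Call a form $f(x,u,v)$ of degree $n$ \emph{monic} if the coefficient of $x^n$
is $1$. Let $\mathcal H_n$ be the closed set of real monic forms of degree $n$
for which $f(\cdot,u,v)$ has only real roots whenever $(u,v)\in\R^2$. Denote the
ordered roots by $a^f(u,v)$. We call $f$ \emph{strict} if these roots are
distinct for $(u,v)\ne0$. A form $g\in\mathcal H_{n-1}$ is an \emph{interlacer}
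of $f$ if $a^g(u,v)$ interlaces $a^f(u,v)$ for all $(u,v)$.

For Hermitian $A,B$ the form $\det(x-uA-vB)$ lies in $\mathcal H_n$. We need the
converse and an approximation theorem.

\begin{theorem}\cite{HV,LPR}\label{T:HV}
Every $f\in\mathcal H_n$ equals $\det(x-uA-vB)$ for some real symmetric
$n\times n$ matrices $A,B$.
\end{theorem}

\begin{theorem}\cite{Nu}\label{T:Nuij}
The strict forms are dense in $\mathcal H_n$, and they form an open subset of
the affine space of real monic forms.
\end{theorem}

The forms defining a singular complex curve lie in a proper algebraic subset.
Hence the strict forms defining a smooth complex curve are dense in
$\mathcal H_n$.

A Borel subset of a product of Polish spaces whose sections are nonempty and
compact contains the graph of a Borel map \cite[Theorem 18.18]{Ke}. In
Theorem \ref{T:HV} the set of pairs $(A,B)$ representing $f$ is compact. Thus a
random element of $\mathcal H_n$ can be represented by a random pair of real
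symmetric matrices.

\section{A random interlacer for hyperbolic curves}

\subsection{Square roots of an interlacer}
Until the proof of Theorem \ref{T:main}, we fix $n\ge2$ and a strict
$f\in\mathcal H_n$ whose complex projective curve $Y$ is smooth. Thus $Y$ is
irreducible of genus $\binom{n-1}2$. The derivative $f_x$ does not vanish on the
compact real curve $Y(\R)$. By a \emph{fibre} we mean the set of $n$ distinct
real points $(a_i:u:v)$ with $a=a^f(u,v)$, for a real $(u,v)\ne0$.

A form $g$ of degree $n-1$ defines a function $g/f_x$ on $Y(\R)$, and this
function determines $g$. Lagrange interpolation on a fibre $\{P_1,\dots,P_n\}$
gives
\begin{equation}\label{E:weights}
g(x,u,v)=\sum_{i=1}^n\frac g{f_x}(P_i)\prod_{j\ne i}(x-a_j).
\end{equation}
So the sum of $g/f_x$ over a fibre is the coefficient of $x^{n-1}$ in $g$. In
particular it is the same for all fibres. We call it the \emph{mass}
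$m(g/f_x)$.

Let $W$ be the finite-dimensional space of the functions $g/f_x$ with $g$ real.
It contains the constant function $1$, which has mass $n$. By
\eqref{E:weights}, the interlacers of $f$ correspond to the points of the
compact convex set
\[
K=\{w\in W:\ w\ge0,\ m(w)=1\}.
\]

\begin{example}\label{Ex:conic}
Let $f=x^2-u^2-v^2$. The interlacers are the forms $x-\xi u-\eta v$ with
$\xi^2+\eta^2\le1$, so $K$ is the unit disc. Its boundary consists of the
functions $w$ which have a zero on the real conic.
\end{example}

\begin{lemma}\label{L:root}
Let $w\in K$ and let $Z\subset Y(\R)$ be its zero set. Then $Z$ is finite, and
the restriction map $W\to\R^Z$ is surjective. Moreover, there are
$h_1,\dots,h_{2n-2}\in W$ of mass zero and continuous functions
$r_1,\dots,r_{2n-2}\ge0$ on $Y(\R)$ with the following properties.

(a) $h_k^2=4wr_k$ for every $k$.

(b) $\sum_kr_k=1-w$.

(c) $\sum_kh_k(P)h_k(Q)=4w(P)\bigl(\delta_{PQ}-w(Q)\bigr)$ whenever $P$ and $Q$
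lie in the same fibre.
\end{lemma}

\begin{proof}
Write $w=g/f_x$. The divisor of $g$ on $Y$ has degree $n(n-1)$ and is invariant
under conjugation. Since $w\ge0$, each real point occurs in it with even
multiplicity. It can therefore be written as $S+\overline S$, with $S$ effective
of degree $\binom n2$. In particular $Z$ is finite, and $Z\le S$ when $Z$ is
regarded as a reduced divisor.

For a divisor $D$, let $L(D)$ consist of zero and the rational functions
$\varphi$ with $\dv\varphi+D\ge0$. Put $L=L(S)$. The Riemann--Roch theorem gives
\[
\dim L\ge\binom n2-\binom{n-1}2+1=n.
\]
Let $\psi^*(P)=\overline{\psi(\overline P)}$. For $\varphi,\psi\in L$, the
product $\varphi\psi^*g$ is a regular section of $\mathcal O_Y(n-1)$. As $Y$ is
a smooth plane curve, it is the restriction of a unique complex form
$[\varphi,\psi]$ of degree $n-1$. Let $\langle\varphi,\psi\rangle$ be the
coefficient of $x^{n-1}$ in this form. Note that $1\in L$ and
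$\langle1,1\rangle=1$.

Near a real point $P$, the function $w$ has a real analytic square root
$\sigma$ with $\sigma(P)\ge0$. Its order at $P$ is the multiplicity of $P$ in
$S$. Thus $\varepsilon_P(\varphi)=(\varphi\sigma)(P)$ is a linear functional on
$L$. We have $\varepsilon_P(1)=\sqrt{w(P)}$ and
\[
\frac{[\varphi,\psi]}{f_x}(P)=\varepsilon_P(\varphi)\overline{\varepsilon_P(\psi)}.
\]
By \eqref{E:weights}, for every fibre $\{P_1,\dots,P_n\}$,
\[
\langle\varphi,\psi\rangle=\sum_{i=1}^n\varepsilon_{P_i}(\varphi)
\overline{\varepsilon_{P_i}(\psi)}.
\]
If $\langle\varphi,\varphi\rangle=0$, then $\varphi$ vanishes on the infinite
set $Y(\R)\setminus Z$, so $\varphi=0$. Hence $\langle\ ,\ \rangle$ is an inner
product, and $(\varepsilon_{P_1},\dots,\varepsilon_{P_n}):L\to\mathbb C^n$ is an
isometry. Since $\dim L\ge n$, this map is unitary.

We now prove the surjectivity. Let $H=P_1+\dots+P_n$, a line section of $Y$. The
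kernel of the above isometry is $L(S-H)$, so $L(S-H)=0$. Since
$Z-2H\le S-H$, also $L(Z-2H)=0$. The canonical class of $Y$ is $(n-3)H$, so
Serre duality gives $H^1(Y,\mathcal O_Y((n-1)H-Z))=0$. Hence $g'/f_x$ takes
arbitrary values on $Z$ as $g'$ runs over the complex forms of degree $n-1$.
Taking real parts shows that $W\to\R^Z$ is onto.

Finally, choose an orthonormal basis $1,\varphi_1,\dots,\varphi_{n-1}$ of $L$.
Let $t_1,\dots,t_{2n-2}$ be the functions $\varphi_j$ and $\sqrt{-1}\varphi_j$,
and define
\[
h_k=\frac{[t_k,1]+[1,t_k]}{f_x},\qquad
r_k(P)=\bigl(\re\varepsilon_P(t_k)\bigr)^2.
\]
The numerator of $h_k$ is a real form, and $m(h_k)=2\re\langle t_k,1\rangle=0$.
Locally $r_k=(\re t_k\sigma)^2$, so $r_k$ is continuous. We have
$h_k(P)=2\sqrt{w(P)}\,\re\varepsilon_P(t_k)$, which gives (a). For $P,Q$ in one
fibre, unitarity gives
\[
\sum_k\re\varepsilon_P(t_k)\,\re\varepsilon_Q(t_k)
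=\re\sum_{j=1}^{n-1}\varepsilon_P(\varphi_j)\overline{\varepsilon_Q(\varphi_j)}
=\delta_{PQ}-\sqrt{w(P)w(Q)}.
\]
Both (b) and (c) follow.
\end{proof}

\subsection{The maximum principle}
The next proposition is where the hypothesis $\al\le2$ enters.

\begin{proposition}\label{P:max}
Let $\theta\ge\frac12$. Let $\Psi$ be a polynomial function on $W$ whose
restriction to $K$ attains its maximum at $w$. With $h_k$ as in
Lemma \ref{L:root},
\begin{equation}\label{E:max}
\frac14\sum_kD^2\Psi(w)[h_k,h_k]+\theta\,D\Psi(w)[1-nw]\le0.
\end{equation}
\end{proposition}

\begin{proof}
We claim that if $b\in W$ has mass zero and $b\ge r_k$ on $Z$, then
\begin{equation}\label{E:second}
\tfrac12D^2\Psi(w)[h_k,h_k]+D\Psi(w)[b]\le0.
\end{equation}
The function $1-nw$ has mass zero and equals $1$ on $Z$. After adding a small
positive multiple of it to $b$, we may assume that $b>r_k$ on $Z$.

For real $s$ put $w_s=w+sh_k+s^2b$, which has mass one. By
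Lemma \ref{L:root}(a), $|sh_k|\le w+s^2r_k$. Hence $w_s\ge0$ on the open set
$\{b>r_k\}$, which contains $Z$. On the compact complement of this set, $w$ has
a positive lower bound, so $w_s\ge0$ there when $|s|$ is small. Thus $w_s\in K$
for small $|s|$, and $s\mapsto\Psi(w_s)$ has a local maximum at $0$. The
coefficient of $s^2$ in this polynomial is the left side of \eqref{E:second}.
This proves the claim.

For each $k\ge2$, Lemma \ref{L:root} provides $b_k\in W$ with $b_k=r_k$ on $Z$.
Subtracting $m(b_k)w$, we may assume that $b_k$ has mass zero. Set
\[
b_1=2\theta(1-nw)-\sum_{k\ge2}b_k.
\]
It has mass zero, and Lemma \ref{L:root}(b) gives $b_1=r_1+2\theta-1\ge r_1$ on
$Z$. Apply \eqref{E:second} to each pair $(h_k,b_k)$, add the inequalities and
divide by $2$.
\end{proof}

\subsection{The existence of the random interlacer}
On polynomials in $w_1,\dots,w_n$ consider the Wright--Fisher operator
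\[
\mathcal G=\sum_{i,j}w_i(\delta_{ij}-w_j)\partial_i\partial_j
+\theta\sum_i(1-nw_i)\partial_i .
\]

\begin{lemma}\label{L:poisson}
Let $\phi$ be a polynomial and $\overline\phi$ its mean under
$\mathrm{Dir}_n(\theta)$. There is a polynomial $\psi$ with
$\phi=\overline\phi-\mathcal G\psi$.
\end{lemma}

\begin{proof}
For a monomial $w^\gamma$ of degree $d$,
\[
\mathcal Gw^\gamma=\sum_i\gamma_i(\gamma_i-1+\theta)w^{\gamma-e_i}
-d(d-1+n\theta)w^\gamma .
\]
By induction on the degree, every polynomial is a constant plus an element of
the image of $\mathcal G$. The mean of $w^\gamma$ is
$\prod_i(\theta)_{\gamma_i}/(n\theta)_d$, so the displayed expression has mean
zero. This identifies the constant.
\end{proof}

\begin{lemma}\label{L:smooth}
Let $\theta\ge\frac12$. There is a probability measure on $K$ under which the
restriction of $w$ to each fibre has the law $\mathrm{Dir}_n(\theta)$.
\end{lemma}

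\begin{proof}
Let $\mathcal V\subset C(K)$ be the space of finite sums
\[
\Phi(w)=\sum_j\phi_j(w|_{H_j}),
\]
where the $H_j$ are fibres, each with an ordering of its points, and the
$\phi_j$ are real polynomials. We show that
\begin{equation}\label{E:dual}
\sum_j\overline{\phi_j}\le\max_K\Phi .
\end{equation}
Write $\phi_j=\overline{\phi_j}-\mathcal G\psi_j$ by Lemma \ref{L:poisson}, and
let $w$ maximize $\Psi(w)=\sum_j\psi_j(w|_{H_j})$ on $K$. Each summand of $\Psi$
involves only one fibre. So by Lemma \ref{L:root}(c), the left side of
\eqref{E:max} equals $\sum_j(\mathcal G\psi_j)(w|_{H_j})$. Proposition
\ref{P:max} then gives $\Phi(w)\ge\sum_j\overline{\phi_j}$, which proves
\eqref{E:dual}.

Applying \eqref{E:dual} to $\Phi$ and $-\Phi$ shows that
$\Phi\mapsto\sum_j\overline{\phi_j}$ is a well-defined linear functional on
$\mathcal V$. By the Hahn--Banach theorem, it extends to a linear functional on
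$C(K)$ that is bounded above by $\max_K$. Such a functional is positive and takes
the value $1$ on constants equal to $1$, so it is integration against a
probability measure. On every fibre this measure has the Dirichlet moments, and
moments determine a measure on the simplex.
\end{proof}

We can now remove the assumptions on $f$.

\begin{theorem}\label{T:main}
Let $\theta\ge\frac12$ and $n\ge2$. For every $f\in\mathcal H_n$ there is a
probability measure $\pi_f$ on the interlacers of $f$ such that, for
$g\sim\pi_f$ and every $(u,v)\in\R^2$,
\begin{equation}\label{E:admissible}
a^g(u,v)\sim\Lambda\bigl(a^f(u,v),\cdot\bigr).
\end{equation}
The map $f\mapsto\pi_f$ can be chosen Borel.
\end{theorem}

\begin{proof}
Call a probability measure on $\mathcal H_{n-1}$ \emph{admissible} for $f$ if it
satisfies \eqref{E:admissible}. Such a measure is carried by the interlacers of
$f$: interlacing holds almost surely at all rational $(u,v)$, and then
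everywhere by continuity.

If $f$ is strict and its curve is smooth, an admissible measure exists by
Lemma \ref{L:smooth}, \eqref{E:weights} and \eqref{E:lagrange}. When $f$ ranges
over a bounded subset of $\mathcal H_n$, its roots are uniformly bounded on the
circle $u^2+v^2=1$. So are the roots of its interlacers. These interlacers
therefore lie in a compact subset of $\mathcal H_{n-1}$.

By \eqref{E:lagrange}, $\Lambda(a,\cdot)$ is weakly continuous in $a$. Hence the
pairs $(f,\pi)$ with $\pi$ admissible for $f$ form a closed set with compact
sections. By Theorem \ref{T:Nuij}, any $f$ is a limit of strict forms with
smooth curves. A weak limit point of their admissible measures is admissible
for $f$. So all sections are nonempty, and the selection theorem quoted in
section 2 completes the proof.
\end{proof}

\begin{remark}\label{R:sharp}
1. The bound on $\theta$ is sharp. In Example \ref{Ex:conic}, condition
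\eqref{E:admissible} says that for every unit vector $(u,v)$, the variable
$\xi u+\eta v$ has the law of $w_1-w_2$ with $w\sim\mathrm{Dir}_2(\theta)$. This
law is carried by $[-1,1]$ and has second moment $1/(2\theta+1)$. Hence
$\xi^2+\eta^2\le1$ almost surely, while
\[
\E(\xi^2+\eta^2)=\frac2{2\theta+1}.
\]
This forces $\theta\ge\frac12$. For the three Pauli matrices, the same argument
forces $\theta\ge1$.

2. The linear form $d(u,v)=|a^f(u,v)|-|a^g(u,v)|$ has the law of
$\sum_iw_ia^f_i(u,v)$. If $\gamma$ is an independent $\mathrm{Gamma}(n\theta)$
variable, then
\[
\E\,e^{\gamma d(u,v)}=f(1,u,v)^{-\theta}
\]
near the origin. Thus one coefficient of $g$ gives a Laplace representation of
$f^{-\theta}$, the object studied in \cite{SS,W}. It is the control of the whole
form $g$ that allows the construction to be iterated.

3. Some restriction on the space of matrices is necessary. On the space of all
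real symmetric $n\times n$ matrices $X$, the same formula would make
$\det(1-X)^{-\theta}$ a Laplace transform. By Gindikin's theorem
\cite[Chapter VII]{FK}, this requires $2\theta$ to be an integer or to exceed
$n-1$.
\end{remark}

\section{Jack functions on pencils and addition of matrices}
In this section $0<\al\le2$, that is, $\beta\ge1$, unless stated otherwise.

\subsection{The realization on a pencil}

\begin{theorem}\label{T:pencil}
Let $A,B$ be $n\times n$ Hermitian matrices. There are random real symmetric
matrices $A_k,B_k$ of size $k=1,\dots,n$ with the following properties.

(a) For every $(u,v)\in\R^2$, the spectra of $uA_k+vB_k$, $k=n,\dots,1$, form
the $\beta$-corners process whose top row is the spectrum of $uA+vB$.

(b) For all $(u,v)\in\R^2$ and $l(\la)\le n$,
\[
\frac{J_\la(uA+vB)}{J_\la(1^n)}
=\E\prod_{k=1}^n\det(uA_k+vB_k)^{\la_k-\la_{k+1}}.
\]

(c) Put $\xi_k=\tr A_k-\tr A_{k-1}$ and $\eta_k=\tr B_k-\tr B_{k-1}$, where
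traces of size zero vanish. For all $(u,v)\in\R^2$ and $z\in\mathbb C^n$,
\[
F(uA+vB;z)=\E\exp\sum_{k=1}^nz_k(u\xi_k+v\eta_k).
\]

For $\al>2$ there is a pair of real symmetric $2\times2$ matrices for which
none of (a), (b), (c) can hold.
\end{theorem}

\begin{proof}
Put $f_n=\det(x-uA-vB)$. Given $f_n,\dots,f_k$, sample $f_{k-1}$ from
$\pi_{f_k}$. By Theorem \ref{T:HV}, write $f_k=\det(x-uA_k-vB_k)$.

Fix $(u,v)$. By \eqref{E:admissible}, the conditional law of
$a^{f_{k-1}}(u,v)$ given $f_n,\dots,f_k$ is $\Lambda(a^{f_k}(u,v),\cdot)$. This
proves (a). Parts (b) and (c) follow from \eqref{E:corners} and
\eqref{E:laplace}.

For the last assertion, take $A,B$ with $\det(x-uA-vB)=x^2-u^2-v^2$. Each of
(a), (b) with $\la=(r)$ for all $r$, and (c) with $z=(t,0)$, implies that
$uA_1+vB_1$ has the law of $w_1-w_2$ for every unit vector $(u,v)$. By
Remark \ref{R:sharp}, this is impossible when $\al>2$.
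\end{proof}

\begin{corollary}
Let $\al>0$ be arbitrary. The following are equivalent.

(a) $\al\le2$.

(b) For all $n$, all Hermitian $A,B$ and all $z\in\R^n$, the function
$(u,v)\mapsto F(uA+vB;z)$ is the Laplace transform of a probability measure on
$\R^2$.
\end{corollary}

\begin{proof}
Theorem \ref{T:pencil}(c) gives one implication. For the other, take the conic
of Example \ref{Ex:conic} and $z=(1,0)$, and apply Remark \ref{R:sharp}.
\end{proof}

\subsection{Rank one perturbations}
The following random polynomial is the standard $\beta$-analogue of a rank one
perturbation \cite{FR}. We derive its Jack moments from Theorem \ref{T:OO}. The
lemma holds for all $\theta>0$.

\begin{lemma}\label{L:rankone}
Let $a\in\R^n$ and $y\in\R$, and let $\gamma_1,\dots,\gamma_n$ be independent
$\mathrm{Gamma}(\theta)$ variables. Let $a'$ be the roots of
\begin{equation}\label{E:rankone}
\prod_{j}(s-a_j)-y\sum_i\gamma_i\prod_{j\ne i}(s-a_j).
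\end{equation}
Then, as formal power series in $z$,
\[
\E\,F(a';z)=F(a;z)\prod_{i=1}^n(1-yz_i)^{-\theta}.
\]
\end{lemma}

\begin{proof}
The coefficients on both sides are polynomials in $(a,y)$. So we may assume that
$y>0$ and that all $a_i\ge0$. Let $N>n$ be large, and put $\kappa=N\theta y$ and
$x=1-a/\kappa\in[0,1]^n$.

Apply Theorem \ref{T:OO} to the $N$-tuple $(x,0^{N-n})$. The polynomial
\eqref{E:lagrange} then has $N-n-1$ roots at zero. Its other roots
$x'\in[0,1]^n$ are those of
\[
\gamma_0\prod_j(X-x_j)+X\sum_i\gamma_i\prod_{j\ne i}(X-x_j),
\]
where $\gamma_0$ is an independent $\mathrm{Gamma}((N-n)\theta)$ variable. For
$l(\la)\le n$ we obtain
\begin{equation}\label{E:mult}
\E\,\Omega_\la(x')=\frac{((N-1)\theta)_\la}{(N\theta)_\la}\,\Omega_\la(x).
\end{equation}

Substitute $X=1-s/\kappa$. The entries of $\kappa(1-x')$ are the roots of
\[
\frac{\gamma_0}\kappa\prod_j(s-a_j)
-\Bigl(1-\frac s\kappa\Bigr)\sum_i\gamma_i\prod_{j\ne i}(s-a_j).
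\]
As $N\to\infty$ we have $\gamma_0/\kappa\to1/y$ in probability. So these roots
converge in law to $a'$.

Take $\la=[\kappa z]$ with $z_1\ge\dots\ge z_n\ge0$. The factor in
\eqref{E:mult} is
\[
\prod_{i=1}^n\frac{\Gamma((N-i)\theta+\la_i)\,\Gamma((N-i+1)\theta)}
{\Gamma((N-i+1)\theta+\la_i)\,\Gamma((N-i)\theta)}
\longrightarrow\prod_{i=1}^n(1+yz_i)^{-\theta}.
\]
By \eqref{E:corners}, $0\le\Omega_\la\le1$ on $[0,1]^n$. Bounded convergence and
the locally uniform limit \eqref{E:limit} now give
\[
\E\,F(-a';z)=F(-a;z)\prod_i(1+yz_i)^{-\theta}.
\]
We have $\max_i|a_i'|\le\max_ia_i+y\sum_i\gamma_i$. So by \eqref{E:laplace},
both sides are analytic near $z=0$, and they agree there. Since
$F(-a;z)=F(a;-z)$, the lemma follows.
\end{proof}

\subsection{Littlewood--Richardson coefficients and sums of matrices}
Let $\ell_1,\dots,\ell_M$ be real linear forms in $(u,v)$, and let $\omega$ be a
positive semidefinite quadratic form in $(u,v)$. The $\ell_j$ are the parameters
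of a Wishart term, and $\omega$ is the variance of a Gaussian term. Define a
specialization $\rho_{u,v}$ of the ring of symmetric functions by
\[
p_k(\rho_{u,v})=\sum_{j=1}^M\ell_j(u,v)^k+\delta_{k2}\,\al\,\omega(u,v).
\]

\begin{theorem}\label{T:addition}
Let $A_0,B_0$ be $n\times n$ Hermitian matrices. There are random real symmetric
$n\times n$ matrices $A,B$ such that, for all $(u,v)\in\R^2$ and $l(\la)\le n$,
\begin{equation}\label{E:addition}
\E\,\frac{P_\la(uA+vB)}{(n\theta)_\la}
=\sum_{\mu,\nu}C^\la_{\mu\nu}\,\frac{P_\mu(uA_0+vB_0)}{(n\theta)_\mu}\,
P_\nu(\rho_{u,v}),
\end{equation}
where $l(\mu),l(\nu)\le n$. If each $\ell_j$ is a multiple of $u$ or of $v$, and
$\omega$ has no term $uv$, then the spectra of $A$ and $B$ can be taken
independent.
\end{theorem}

\begin{proof}
By \eqref{E:cauchy} and \eqref{E:bessel}, formula \eqref{E:addition} is the
coefficient of $Q_\la(z)$ in the identity
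\begin{equation}\label{E:generating}
\E\,F(uA+vB;z)=F(uA_0+vB_0;z)\prod_{i=1}^n
\Bigl(e^{\omega z_i^2/2}\prod_{j=1}^M(1-\ell_jz_i)^{-\theta}\Bigr).
\end{equation}

Suppose first that $\omega=0$. Start with $f^{(0)}=\det(x-uA_0-vB_0)$. Given
$f^{(0)},\dots,f^{(j-1)}$, sample $g$ from $\pi_{f^{(j-1)}}$, taking $g=1$ if
$n=1$. Sample an independent $\mathrm{Gamma}(n\theta)$ variable $\gamma$, and
put
\[
f^{(j)}=f^{(j-1)}-\gamma\,\ell_j\,g .
\]
This is a monic form of degree $n$. A real linear combination of two interlacing
polynomials has only real roots, so $f^{(j)}\in\mathcal H_n$.

Fix $(u,v)$. Conditionally on the past, $f^{(j)}(\cdot,u,v)$ has the law of
\eqref{E:rankone} with $a=a^{f^{(j-1)}}(u,v)$ and $y=\ell_j(u,v)$. Indeed,
$\gamma$ times a Dirichlet vector has independent $\mathrm{Gamma}(\theta)$
entries. Use Theorem \ref{T:HV} to write $f^{(M)}=\det(x-uA-vB)$. Then $M$
applications of Lemma \ref{L:rankone} give \eqref{E:generating}.

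For the independence, order the forms so that the multiples of $u$ come first.
These steps do not change the polynomial at $(u,v)=(0,1)$, and the remaining
steps do not change it at $(1,0)$. So the spectrum of $A$ is determined by the
first group of steps. Conditionally on that group, the spectrum of $B$ is
obtained from the spectrum of $B_0$ by the Markov transitions
\eqref{E:rankone}. Its conditional law is therefore deterministic, which is the
required independence.

In general write $\omega=\ell^2+\ell'^2$. If $\omega$ has no term $uv$, take
$\ell$ to be a multiple of $u$ and $\ell'$ a multiple of $v$. Apply the case
already proved, with $R$ copies of each of the four forms
\[
\pm\ell/\sqrt{2R\theta},\qquad\pm\ell'/\sqrt{2R\theta}
\]
appended to the list. As $R\to\infty$, each power sum of the enlarged list
tends to $p_k(\rho_{u,v})$. So the right side of \eqref{E:addition} converges
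to the desired value.

The $P_\la$ span the symmetric polynomials. Hence $\E(\tr A^2)^k$ and
$\E(\tr B^2)^k$ are bounded in $R$ for every $k$. The laws of $(A,B)$ are thus
tight, and every polynomial in the entries is uniformly integrable. Any weak
limit point satisfies \eqref{E:addition}. Independence of the two spectra is
preserved in the limit.
\end{proof}

Recall that the \emph{$\beta$-Hermite ensemble} is the law on
$a_1\ge\dots\ge a_n$ with density proportional to
$\prod_{i<j}(a_i-a_j)^\beta e^{-\sum_ia_i^2/2}$. It satisfies
$\E\,F(a;z)=e^{\sum_iz_i^2/2}$ \cite{BF,KX}.

\begin{corollary}\label{C:hermite}
For every real $\beta\ge1$ and every $n$, there are random real symmetric
$n\times n$ matrices $A,B$ with independent spectra such that, for every
$\phi\in\R$, the spectrum of $A\cos\phi+B\sin\phi$ is the $\beta$-Hermite
ensemble.
\end{corollary}

\begin{proof}
Take $A_0=B_0=0$, $M=0$ and $\omega=u^2+v^2$. By \eqref{E:generating}, the
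spectrum of $A\cos\phi+B\sin\phi$ has the same symmetric moments as the
$\beta$-Hermite ensemble. After a uniformly random permutation of the
coordinates, all moments agree. A law with Gaussian tails is determined by its
moments.
\end{proof}

\begin{remark}
For $\beta>1$, the two matrices in Corollary \ref{C:hermite} cannot be replaced
by three, already when $n=2$. The traceless parts of three real symmetric
$2\times2$ matrices define a linear map $\R^3\to\R^2$, which has a kernel. So
for a uniformly random unit vector of coefficients, the eigenvalue gap is less
than $\epsilon$ with probability at least $c\epsilon^2$, for some $c>0$ and all
small $\epsilon$. In the $\beta$-Hermite ensemble this probability is
$O(\epsilon^{\beta+1})$.
\end{remark}

\begin{remark}\label{R:stanley}
Let $A_0=B_0=0$ and $\omega=0$, and let the linear forms be
$uy_1,\dots,uy_r$ and $vy'_1,\dots,vy'_s$. Then \eqref{E:addition} becomes
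\[
\E\,P_\la(uA+vB)=(n\theta)_\la\sum_{\mu,\nu}
C^\la_{\mu\nu}\,u^{|\mu|}v^{|\nu|}P_\mu(y)P_\nu(y').
\]
Thus the coproduct of Jack functions is realized by adding matrices with
independent spectra. In particular, the spectra of $A$, $B$ and $A+B$ have the
laws prescribed by the Littlewood--Richardson coefficients, and they satisfy
Horn's inequalities almost surely.

Nonnegativity of the individual $C^\la_{\mu\nu}$ would give more. It would give
a law for the spectrum of $A+B$ when the spectra of $A$ and $B$ are both fixed
\cite{GM}. The measures $\pi_f$ are obtained by duality and need not be unique,
and we have not shown that they can be chosen to produce this conditional law.
\end{remark}

\end{document}
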